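# Torsion, symplectic volume and Witten's asymptotic expansion for Seifert manifolds in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charles and Jeffrey showed that, at irreducible representations of a Seifert manifold group in a compact semisimple group, the Reidemeister density is an explicit multiple of a Liouville density. We extend their formula to all representations in compact groups and all completely reducible representations in reductive groups. We then prove the asymptotic expansion conjecture for these manifolds, for every compact, simple, simply connected gauge group. When the Euler number is nonzero, we show that the extended density gives the leading coefficient of every component of the moduli space, including reducible, singular and degenerate components.

## 1. Introduction

Let $\Sigma$ be a compact oriented surface of genus $g$ with $n\ge1$ boundary circles. Let $X$ be the Dehn filling of $\Sigma\times S^1$, with the product orientation, whose fundamental group is
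$$\Gamma=\Big\langle a_i,b_i,c_j,\gamma_0\ \Big|\ \gamma_0\text{ central},\ \prod_{i=1}^g[a_i,b_i]\prod_{j=1}^n c_j=1,\ c_j^{p_j}=\gamma_0^{q_j}\Big\rangle .$$
Here $p_j\ge1$ and $\gcd(p_j,q_j)=1$. These are the Seifert manifolds of [CJ], namely the closed oriented 3-manifolds with a locally free circle action.

Choose integers with $p_jp_j'+q_jq_j'=1$. The core of the $j$-th solid torus is $\gamma_j=c_j^{q_j'}\gamma_0^{p_j'}$, and $c_j=\gamma_j^{q_j}$, $\gamma_0=\gamma_j^{p_j}$. Put
$$E=\sum_j q_j/p_j,\qquad N=2g-2+n,\qquad e(t)=e^{2\pi it}.$$
The Euler number of $X$ is $-E$.

### 1.1 Previous results

**Torsion.** Charles and Jeffrey [CJ] compare the Reidemeister and Liouville densities at irreducible representations in compact connected groups with finite centre. McLellan [Mc] treats $U(1)$ when $E\neq0$. Acyclic torsions were computed by Freed [Fr] and Kitano [Ki], among others. Rumin and Seshadri [RS] (see also [Ru]) compute the analytic torsion of unitary representations on CR Seifert manifolds, for which $E\ne0$. In that case Theorem A(i) below is a combinatorial counterpart of their formula.

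**Asymptotics.** The motivation of [CJ] is Witten's conjecture that Reidemeister volumes govern the asymptotics of the Witten–Reshetikhin–Turaev (WRT) invariants.

- For $SU(2)$, expansions for Seifert manifolds were obtained by Rozansky [Ro] and Hansen [Ha]. Charles [Ch] proved the conjecture for $E\ne0$ and one exceptional fibre, with the leading terms at irreducible representations. The expansion conjecture for Seifert homology spheres is proved in [A+]. For plumbed manifolds see [Mu].
- In higher rank, expansions are known for certain torus bundles [Je], lens spaces [HT], and finite order mapping tori [An, AH], which have $E=0$. Murakami and Terashima [MT], who study Seifert homology spheres, list the higher rank conjecture as open. A general result for $SU(n)$ is reported as a private communication in [HT]; I know of no written proof.

### 1.2 The torsion formula

Let $V$ be a finite-dimensional real semisimple $\Gamma$-module with an invariant nondegenerate symmetric form, of any signature. The main example is $V=\mathfrak g$ with the action $\operatorname{Ad}\rho$. Here $\rho$ may be any representation in a compact group $G$, or any completely reducible representation in a real or complex reductive group.

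Write $H^i=H^i(X;V)$, $h^i=\dim H^i$, and $V_j=V^{\gamma_j}$ for $0\le j\le n$. Let $\Delta(\gamma)>0$ be the square root of the absolute value of the product of the nonzero eigenvalues of $\gamma-1$ on $V$. We take torsions in absolute value, normalised so that a circle with semisimple holonomy $\gamma$ has torsion $\Delta(\gamma)^2$.

Give $H^0=V^\Gamma$ a unit volume element and $H^1$ an arbitrary one. Give $H^3$ and $H^2$ the Poincaré dual elements. The square root of the torsion is then a density $\mu_X$ on $H^1$. When $h^0=0$ it is the density of [CJ].

The space
$$H^1_{\rm par}=\ker\big(H^1(\Sigma;V_0)\to H^1(\partial\Sigma;V_0)\big)$$
carries the symplectic intersection form $\Omega$, with Liouville density $\mu_\Omega$. Set
$$C=\Delta(\gamma_0)^{-N}\prod_{j=1}^n\frac{\Delta(\gamma_j)}{p_j^{\dim V_j/2}} .$$

**Theorem A.**

(i) *There is a natural injection $H^1_{\rm par}\to H^1$. If $E\ne0$, it is bijective. If $E=0$, evaluation on $\gamma_0$ identifies its cokernel with $V^\Gamma$. Moreover*
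$$\mu_X=\begin{cases}C\,|E|^{-h^0/2}\,\mu_\Omega,&E\ne0,\\ C\,\mu_\Omega\otimes\operatorname{vol}_{V^\Gamma},&E=0.\end{cases}$$

(ii) *If $G$ is a compact Lie group and $E\neq0$, then $\mathcal M=\operatorname{Hom}(\Gamma,G)/G$ is a finite disjoint union of open and closed subsets. Each is the moduli space of representations of $\pi_1\Sigma$ in a centraliser $L=Z_G(v)$ with prescribed boundary conjugacy classes, and $C$ is constant on each.*

If $\rho$ is irreducible and the centre of $G$ is finite, then $h^0=0$ and $\Delta(\gamma_0)=1$. Part (i) is then the main theorem of [CJ].

### 1.3 The asymptotic expansion

Let $G$ be compact, simple and simply connected, with maximal torus $T=\mathfrak t/\Lambda$. Normalise the invariant inner product so that short coroots have squared length 2. Volumes of groups are Riemannian, and the volume of a finite group is its order. Put
$$\operatorname{CS}(A)=\int_X\tfrac12\langle A\wedge dA\rangle+\tfrac16\langle A\wedge[A\wedge A]\rangle\in\mathbb R/\mathbb Z .$$
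Let $Z_r(X)$ be the WRT invariant at shifted level $r=k+h^\vee$, with $Z_r(S^2\times S^1)=1$. There are two conventions, exchanged by complex conjugation. Formula (5) below fixes ours.

**Theorem B.** *For every $X$ and $G$ as above, there are a finite set $S\subset \operatorname{CS}(\mathcal M)$, a number $d\in\frac12\mathbb Z$ and constants $a_{\phi,m}$ such that*
$$Z_r(X)\sim\sum_{\phi\in S}e(r\phi)\sum_{m\ge0}a_{\phi,m}\,r^{d-m/2}\qquad(r\to\infty).$$

In particular, every phase comes from a flat connection with values in the compact group $G$.

Now let $E\ne0$ and let $\mathcal C$ be a connected component of $\mathcal M$. The subset $\mathcal C^\circ$ on which $h^0$ is minimal is an open dense orbifold (§4). For $[\rho]\in\mathcal C^\circ$ with stabiliser $G_\rho$, there is an $\Omega$-orthogonal splitting
$$H^1=T_\rho\mathcal C^\circ\oplus\mathcal N_\rho .$$
The case $\mathcal N_\rho=0$ is the nondegenerate, or Morse–Bott, case. Define $\Psi_\rho:\mathcal N_\rho\to\operatorname{Lie}G_\rho$ by $\langle\Psi_\rho(u),\eta\rangle=\frac12\Omega(\eta u,u)$. With all dimensions taken on $\mathcal C^\circ$, set
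$$d_{\mathcal C}=\frac{h^1-h^0}2-\frac{\dim\mathcal N}4,\qquad
\operatorname{Vol}(\mathcal C)=\int_{\mathcal C^\circ}\frac1{\operatorname{vol}G_\rho}\int_{\mathcal N_\rho}e^{-\pi|\Psi_\rho|^2/|E|}\,\mu_X .$$

**Theorem C.** *If $E\ne0$, then $0<\operatorname{Vol}(\mathcal C)<\infty$ for every component $\mathcal C$, and*
$$Z_r(X)\sim\sum_{\mathcal C}\zeta_{\mathcal C}\,e\big(r\operatorname{CS}(\mathcal C)\big)\,r^{d_{\mathcal C}}\operatorname{Vol}(\mathcal C)\Big(1+\sum_{m\ge1}a_{\mathcal C,m}r^{-m/2}\Big).$$
*The $\zeta_{\mathcal C}$ are roots of unity, given in (16).*

When $\mathcal N=0$, the exponent $(h^1-h^0)/2$ and the coefficient $\int\mu_X/\operatorname{vol}G_\rho$ are those of the semiclassical prediction. The component may be singular.

When $\mathcal N\neq0$, the exponent is smaller. For example, take $G=SU(2)$, $g=0$ and three fibres $(3,1)$. The representation $\gamma_0\mapsto1$, $c_j\mapsto\operatorname{diag}(e(\frac13),e(-\frac13))$ is isolated, with $h^0=1$ and $h^1=\dim\mathcal N=2$. Its exponent is $0$ rather than $\frac12$.

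I do not identify $\zeta_{\mathcal C}$ with a spectral flow, compute the leading terms when $E=0$, or treat non-orientable bases.

The proofs of Theorems B and C give a rigorous finite-dimensional form of the path integral localisation of Beasley and Witten [BW]. The use of a class function integrated against the surface relation follows Liu's heat kernel method [Li].

## 2. Proof of Theorem A

A class in $H^1_{\rm par}$ has a de Rham representative supported in the interior of $\Sigma$. Pull it back to $\Sigma\times S^1$ and extend it by zero. Two such representatives differ by the differential of a section that is flat near $\partial\Sigma$. This section extends flatly over the solid tori, since $V_0\cap V^{c_j}=V_j$. So we obtain a map $H^1_{\rm par}\to H^1$, and restriction to $\Sigma$ shows that it is injective.

The central element $\gamma_0$ acts semisimply, and hence so do its roots $\gamma_j$. The module $V$ is the orthogonal sum of $(\gamma_0-1)V$, $V_0\cap(V^\Gamma)^\perp$ and $V^\Gamma$. Both sides of the formula are multiplicative, so we treat the three summands separately. We use the standard gluing and product formulas for torsion ([Mi]; [CJ, Appendix B]).

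**Case 1: $\gamma_0-1$ is invertible.** All pieces are acyclic. The torsions of $\Sigma\times S^1$, of a boundary torus and of the $j$-th solid torus are $\Delta(\gamma_0)^{2\chi(\Sigma)}$, $1$ and $\Delta(\gamma_j)^2$. So the torsion of $X$ is $C^2$.

**Case 2: $\gamma_0$ acts trivially and $V^\Gamma=0$.** Here we follow [CJ]. Identify $H^1(\partial\Sigma)$ with $U=\bigoplus_{j\ge1}V_j$. The restriction $\operatorname{res}:H^1(\Sigma)\to U$ is onto, because $H^2(\Sigma,\partial\Sigma)=0$.

The Mayer–Vietoris sequence splits into the identity of $U$ in degree 0 and the sequences
$$0\to H^1\to H^1(\Sigma)\oplus U\xrightarrow{(\alpha,u)\mapsto(\operatorname{res}\alpha-qu,\,-pu)}U\oplus U\to0,$$
$$0\to H^2\to H^1(\Sigma)\xrightarrow{\operatorname{res}}U\to0 .$$
Here $p$ and $q$ act on $V_j$ by $p_j$ and $q_j$. Thus $H^1$ and $H^2$ are both identified with $H^1_{\rm par}$.

Give them the same volume element. The two contributions of $\operatorname{res}$ cancel, and $\Sigma\times S^1$ and its boundary have torsion 1. So the torsion of $X$ is $\prod_j\Delta(\gamma_j)^2/\det p=C^2$.

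Let $t\in\mathbb R/\mathbb Z$ be the fibre coordinate. For compactly supported representatives, the Poincaré pairing is $\int_X\langle\alpha\wedge\beta\rangle\wedge dt=\Omega(\alpha,\beta)$. Passing to the dual volume element of $H^2$ therefore multiplies the torsion by $|\det\Omega|=\mu_\Omega^2$, as required.

**Case 3: $V=\mathbb R$ is trivial.** Integral bases are Poincaré dual, and in such bases the torsion is $1/|\operatorname{Tors}H_1(X;\mathbb Z)|$. We have $H_1(X;\mathbb Z)=\mathbb Z^{2g}\oplus B$, where
$$B=\Big\langle c_j,\gamma_0\ \Big|\ \sum c_j=0,\ p_jc_j=q_j\gamma_0\Big\rangle .$$
The form $\Omega$ is unimodular on $\operatorname{Hom}(\mathbb Z^{2g},\mathbb Z)$. If $E\ne0$, the determinant of the presentation gives $|B|=|E|\prod p_j$, which proves the formula.

If $E=0$, let $m=\operatorname{lcm}(p_j)$. A generator of $\operatorname{Hom}(B,\mathbb Z)$ takes the value $m$ on $\gamma_0$. Since $B/\langle\gamma_0\rangle$ has order $\prod p_j/m$, we get $|\operatorname{Tors}B|=\prod p_j/m^2$. Dividing the generator by $m$ divides the torsion by $m^2$, and gives $1/\prod p_j=C^2$. This proves (i).

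For (ii), embed $G$ in some $U(k)$. Each eigenspace of $\rho(\gamma_0)$ is $\Gamma$-invariant, and its determinant is a character of $H_1(X;\mathbb Z)$. So the order of $\rho(\gamma_0)$ divides $k!\,|B|$.

A compact Lie group has finitely many conjugacy classes of elements of a given order. Hence, up to conjugacy, there are finitely many choices of $v=\rho(\gamma_0)$ and of the classes of the $\rho(c_j)$ in $Z_G(v)$. Each choice defines a closed subset of $\mathcal M$ and determines $C$. The presentation of $\Gamma$ identifies this subset with the stated moduli space. ∎

## 3. Flat connections with given fibre holonomy

From now on $G$ is as in §1.3. Adding fibres $(1,0)$ changes neither $X$ nor $C$, so we assume $N\ge1$.

### 3.1 Notation

Identify $\mathfrak t$ with $\mathfrak t^*$. Let $l$ be the rank, $P=\Lambda^*$ the weight lattice, $R^+$ the positive roots, $\delta$ their half sum, and $W$ the Weyl group. Put
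$$D(y)=\prod_{\alpha\in R^+}2\sin\pi\langle\alpha,y\rangle=i^{-|R^+|}\sum_{\sigma\in W}\operatorname{sgn}(\sigma)\,e(\langle\sigma\delta,y\rangle).$$

For a closed connected subgroup $H\supset T$, write $R_H^+,\delta_H,W_H$ for the corresponding data. Put
$$m_H=|R_H^+|,\qquad \varpi_H(z)=\prod_{\alpha\in R_H^+}2\pi\langle\alpha,z\rangle,\qquad s_H(y)=\prod_{\alpha\in R_H^+}(-1)^{\lfloor\langle\alpha,y\rangle\rfloor}.$$
We use the classical formula $\operatorname{vol}(H/T)=1/\varpi_H(\delta_H)$.

For $x\in\mathfrak t$ and $\nu\in\Lambda$, define
$$y_j(x,\nu)=\frac{x+q_j'\nu}{p_j},\qquad \Phi_j(x,\nu)=\frac{q_j|x|^2+2\langle x,\nu\rangle+q_j'|\nu|^2}{2p_j}.$$

Fix $x_0\in\mathfrak t$, and put $v=\exp x_0$ and $L=Z_G(v)$. Centralisers of elements of $G$ are connected, since $G$ is simply connected. Write $\mathfrak t=\mathfrak s\oplus\mathfrak z$, where $\mathfrak s$ is spanned by the roots of $L$ and $\mathfrak z$ is the centre of its Lie algebra. Let $Q\subset\mathfrak s$ be the coroot lattice of $L$, and $Q^*\subset\mathfrak s$ its dual.

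The universal cover of $L$ is $\tilde L=K\times\mathfrak z$, where $K$ is compact and simply connected with maximal torus $\mathfrak s/Q$. The covering group is $\Lambda/Q$. Write $\exp_K$ for the $K$-component of the exponential map of $\tilde L$. Put $\varpi=\varpi_L$ and
$$\theta=\operatorname{vol}L/\operatorname{vol}K=\operatorname{vol}T/\operatorname{vol}(\mathfrak s/Q).$$

### 3.2 Types

The conjugacy classes in $L$ of solutions of $u^{p_j}=v^{q_j}$ correspond to the orbits of $W_L\ltimes\Lambda$ on $(q_jx_0+\Lambda)/p_j$. Choose a finite set $\Xi_j$ of orbit representatives. A **type** is a tuple $\xi=(\xi_1,\dots,\xi_n)$ obtained from an element of $\prod_j\Xi_j$ by adding $\nu_0$ to its first entry, where $\nu_0$ runs through fixed representatives of $\Lambda/Q$. For a type, put
$$\nu_j=p_j\xi_j-q_jx_0,\qquad y_j=y_j(x_0,\nu_j),\qquad \Phi_\xi=\sum_j\Phi_j(x_0,\nu_j).$$

Call $\xi$ **balanced** if $\sum\xi_j\in\mathfrak s$. The projection $\Lambda/Q\to\mathfrak z$ has finite kernel and its image is a lattice. So only finitely many types are balanced.

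The elements $v$ and $\exp\xi_j$ generate the same subgroup as $\exp y_j$. Hence
$$G_j:=Z_L(\exp\xi_j)=Z_G(\exp y_j)$$
is connected. We index its data by $j$. Its Weyl group $W_j$ is the stabiliser of $\exp\xi_j$ in $W_L$. Connectedness also shows that the conjugacy class of $\exp\xi_j$ in $\tilde L$ maps bijectively to its conjugacy class in $L$.

Consequently, each $\rho$ with $\rho(\gamma_0)=v$ has a unique type $\xi$ such that $\rho|_\Sigma$ lifts to $\tilde L$ with each $c_j$ conjugate to $\exp\xi_j$. Indeed, lift the $\rho(c_j)$ using the representatives in $\Xi_j$. The failure of the surface relation then determines $\nu_0\in\Lambda/Q$.

Let $\mathcal O_j\subset K$ be the conjugacy class of $\exp_K\xi_j$, and define
$$M_\xi=K^{2g}\times\prod_j\mathcal O_j,\qquad F:M_\xi\to K,\qquad F=\prod_i[a_i,b_i]\prod_jc_j .$$
A type is **realised** by a representation exactly when it is balanced and $F^{-1}(1)\ne\emptyset$. Let $Z$ be the identity component of the centre of $L$. The set $\operatorname{Hom}_\xi$ of representations of a realised type is the image of a covering
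$$F^{-1}(1)\times Z^{2g}\to\operatorname{Hom}_\xi\qquad\text{of degree }(\operatorname{vol}Z/\theta)^{2g},\tag{1}$$
because $K\times Z\to L$ has degree $\operatorname{vol}Z/\theta$.

We use three known facts about the group-valued moment map $F$.

- **(F1)** Its fibres are connected [AMM, Theorem 7.2].
- **(F2)** A neighbourhood of $F^{-1}(1)$ is a Hamiltonian $K$-manifold with moment map $\Psi=\log F$. The symplectic slice at a zero is the parabolic cohomology of $\Sigma$ with coefficients in $\mathfrak k$, with its intersection form [GHJW, AMM].
- **(F3)** Along $F^{-1}(1)$, the Liouville density is the invariant probability density of $M_\xi$ multiplied by
$$(\operatorname{vol}K)^{2g}\prod_j\Delta_j\operatorname{vol}(L/G_j),\qquad \Delta_j=\prod_{\alpha\in R_L^+\setminus R_j^+}2|\sin\pi\langle\alpha,\xi_j\rangle| .\tag{2}$$
This is the computation of the volume forms of conjugacy classes, doubles and fusion products in [AMW].

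Suppose $E\ne0$, and let $x_0$ range over the closed fundamental alcove. By the proof of Theorem A(ii), only finitely many pairs $(x_0,\xi)$ are realised. By (F1), the compact sets $\operatorname{Hom}_\xi/L$ are then exactly the components of $\mathcal M$.

**Lemma 1.** *For any $E$, a representation of type $\xi$ has Chern–Simons invariant $\Phi_\xi$ modulo $\mathbb Z$.*

*Proof.* Since $\tilde L$ is simply connected, $\rho|_\Sigma$ is the holonomy of a flat $\mathfrak l$-valued form $A$ equal to $\xi_j\,ds$ near the $j$-th boundary circle, with $s\in\mathbb R/\mathbb Z$. The sign convention for holonomy is immaterial, since $\Phi_j$ is even. Let $A'$ be a $\mathfrak t$-valued form with the same boundary behaviour.

The forms on the segment from $A$ to $A'$ commute with $v$. They therefore define connections on the bundle obtained by gluing the ends of $\Sigma\times[0,1]$ by $v$. Extend them over the solid tori by the given flat connection. The Chern–Weil 4-form of this family vanishes: the family is flat over the solid tori, and elsewhere it is locally pulled back from the 3-manifold $[0,1]\times\Sigma$. So we may compute with $A'+x_0\,dt$, extended flatly over the solid tori.

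Near the $j$-th torus this form equals $\nu_j\,dm+y_j\,d\ell$, where $m,\ell$ are meridian and longitude coordinates with $dm\wedge d\ell=ds\wedge dt$. Extend it instead by $\varphi\nu_j\,dm+y_j\,d\ell$, where $\varphi$ is a radial cutoff vanishing near the core. The resulting global $\mathfrak t$-valued form $A''$ satisfies
$$\tfrac12\int_X\langle A''\wedge dA''\rangle=\tfrac12\sum_j\big(\langle x_0,\xi_j\rangle-\langle y_j,\nu_j\rangle\big).$$

Restoring the flat extension adds the invariant of the connection obtained by gluing the two extensions. This is a $T$-connection on $S^2\times S^1$, the sum of $y_j\,d\ell$ and a connection on $S^2$ of total curvature $\nu_j$. Its invariant vanishes for $y_j=0$ and has gradient $\nu_j$ in $y_j$, so it is $\langle y_j,\nu_j\rangle$. The total is $\frac12\sum_j(\langle x_0,\xi_j\rangle+\langle y_j,\nu_j\rangle)=\Phi_\xi$. ∎

## 4. Gaussian integrals at a singular zero level

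Let a compact group $H$, with an invariant inner product, act on a symplectic manifold $M$ with equivariant moment map $\Psi$. Write $dM$ for the Liouville measure.

At a zero $y$ with stabiliser $H_y$, split the symplectic slice as $S_y\oplus\mathcal N_y$, where $S_y$ is the subspace fixed by the identity component of $H_y$. Let $\Psi_y$ be the quadratic moment map on $\mathcal N_y$, and put $\mathfrak m=\mathfrak h_y^\perp$. The local normal form [SL, §2] identifies a neighbourhood of the orbit with a neighbourhood of the zero section in
$$H\times_{H_y}(\mathfrak m\times S_y\times\mathcal N_y),\qquad\text{with}\qquad|\Psi[k,\eta,s,u]|^2=|\eta|^2+|\Psi_y(u)|^2 .\tag{3}$$

Call $y$ **generic** if $\Psi_y^{-1}(0)=\{0\}$. Equivalently, the stabiliser dimension is constant on $\Psi^{-1}(0)$ near $y$. Generic zeros are open and dense in $\Psi^{-1}(0)$, and their quotient is an orbifold with tangent spaces $S_y$.

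If $\Psi^{-1}(0)/H$ is connected, it has a connected open dense stratum [SL, §5]. In that case the orbifold has constant dimension, and the generic zeros are those of minimal stabiliser dimension. By (F1), (F2), (1) and Theorem A, this justifies the description of $\mathcal C^\circ$ in §1.3.

**Lemma 2.** *Suppose the quotient of the generic zeros has constant dimension $\dim M-2c$. As $t\to\infty$, the measures*
$$\mathbf m_t=t^{c/2}e^{-\pi t|\Psi|^2}dM$$
*converge on compactly supported continuous functions to a locally finite measure $\mathbf m$, carried by the generic zeros. Its image in the quotient is the Liouville measure multiplied by*
$$\frac{\operatorname{vol}H}{\operatorname{vol}H_y}\int_{\mathcal N_y}e^{-\pi|\Psi_y(u)|^2}du .$$

*Proof.* At a generic zero, $c=\dim\mathfrak m+\frac12\dim\mathcal N_y\geq 0$, and $|\Psi_y(u)|$ is bounded below by a positive multiple of $|u|^2$. In the model (3), $dM$ is a smooth positive multiple of the product measure, and equals it where $\eta=0$ and $u=0$. Rescale $\eta$ by $t^{-1/2}$ and $u$ by $t^{-1/4}$. Dominated convergence proves the assertion away from the closed set of nongeneric zeros.

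It therefore suffices to prove the following.

> $(*)$ For compact $B$, we have $\sup_{t>0}\mathbf m_t(B)<\infty$. Moreover $\sup_{t>0}\mathbf m_t(B\cap O)$ is arbitrarily small for a suitable neighbourhood $O$ of the nongeneric zeros.

This property is local. It holds where $\Psi\ne0$, and the rescaling proves it near generic zeros. Near a nongeneric zero $y$ we use induction on $\dim H_y$, over all $M$ and $H$. Zeros with finite stabiliser are generic, which starts the induction.

The factor $t^{\dim\mathfrak m/2}e^{-\pi t|\eta|^2}d\eta$ has mass 1. So (3) reduces $(*)$ to the $H_y$-space $\mathcal N_y$, with $c'=c-\dim\mathfrak m$ and corresponding measures $\mathbf m'_t$. The reduced space of $\mathcal N_y$ is a cone containing a ray, so its dimension $d'=\dim\mathcal N_y-2c'$ is positive.

Nonzero vectors of $\mathcal N_y$ have stabilisers of smaller dimension. By induction, $(*)$ holds on compact subsets of $\mathcal N_y\setminus\{0\}$. Since $\Psi_y$ is quadratic,
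$$\mathbf m'_t(\lambda B)=\lambda^{d'}\,\mathbf m'_{t\lambda^4}(B)\qquad(\lambda>0).$$
Summing over dyadic shells shows that the ball of radius $\lambda$ has mass $O(\lambda^{d'})$, uniformly in $t$. Together with $(*)$ on the remaining compact annulus, this proves $(*)$ near $0$. ∎

**Lemma 3.** *Suppose also that $M$ and $|\Psi|^2$ are real analytic, and that $|\Psi|^2$ has no nonzero critical value. Then for $b\in C_c^\infty(M)$,*
$$\int_Me^{-\pi it|\Psi|^2}b\,dM=(it)^{-c/2}\Big(\int b\,d\mathbf m+o(1)\Big)\qquad(t\to\pm\infty).$$

Here and below, complex powers are principal values.

*Proof.* On a component where $\Psi\equiv0$, we have $c=0$ and the claim is trivial. Otherwise we use a standard consequence of resolution of singularities ([Jq]; [AGV, Chapters 6–7]). The image of $b\,dM$ under $|\Psi|^2$ has a smooth density on $(0,\infty)$. At $0$ this density has a termwise differentiable asymptotic expansion in functions $s^{\alpha-1}(\log s)^k$ with $\alpha>0$.

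The Laplace and Fourier transforms of the density are expanded term by term. By Lemma 2, no term is more singular than $s^{c/2-1}$, and that term has Laplace transform $t^{-c/2}\int b\,d\mathbf m$. Its Fourier transform is obtained by replacing $t$ with $it$. ∎

Apply Lemma 2 to (F2) for a realised type. The total mass $|\mathbf m|$ is positive, and it is finite because $F^{-1}(1)$ is compact.

Passing from $K$ to $L$ adds $\mathfrak z$ to $H^0$. It adds $\mathfrak z^{2g}$, with its Riemannian density, to $H^1_{\rm par}$, and leaves $\mathcal N$ unchanged. The product of $\mathbf m$ with Haar measure descends through (1) to a measure of mass $\theta^{2g}|\mathbf m|$ on $\operatorname{Hom}_\xi$. For $E\neq0$ and $\mathcal C=\operatorname{Hom}_\xi/L$, integration along the $L$-orbits gives
$$\int_{\mathcal C^\circ}\frac1{\operatorname{vol}G_\rho}\int_{\mathcal N_\rho}e^{-\pi|\Psi_\rho|^2}\mu_\Omega=\frac{\theta^{2g}|\mathbf m|}{\operatorname{vol}L}.$$
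We also have $\dim L-c=h^0-\frac12\dim\mathcal N$. Theorem A and a rescaling of $\mathcal N_\rho$ therefore give
$$\operatorname{Vol}(\mathcal C)=C\,|E|^{-(\dim L-c)/2}\,\frac{\theta^{2g}|\mathbf m|}{\operatorname{vol}L}\in(0,\infty).\tag{4}$$

## 5. Localising the WRT invariant

Let $\mathfrak A$ be the open fundamental alcove, and put $t_j(x,\nu)=D(y_j(x,\nu))\,e(r\Phi_j(x,\nu))$. The formula of Hansen and Takata [HT] reads
$$Z_r(X)=\Pi_r\sum_{x\in\mathfrak A\cap P/r}D(x)^{-N}\prod_{j=1}^n\ \sum_{\nu\in\Lambda/p_j\Lambda}t_j(x,\nu),\tag{5}$$
$$\Pi_r=\zeta\,e(\kappa/r)\,\big(r^l(\operatorname{vol}T)^2\big)^{g-1}\prod_jp_j^{-l/2}.$$
Here $\zeta$ is a root of unity and $\kappa$ is rational, both independent of $r$. Up to the framing factor, (5) is the sum $\sum_\lambda S_{\lambda\delta}^{-N}\prod_j\mathcal R(U_j)_{\lambda\delta}$ with $\lambda=rx$. In it, $\mathcal R$ is the modular representation computed in [HT], and $U_j=\left(\begin{smallmatrix}q_j&-p_j'\\p_j&q_j'\end{smallmatrix}\right)$.

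Since $\Lambda$ is an even lattice, substitution gives
$$t_j(wx,w\nu)=\operatorname{sgn}(w)\,t_j(x,\nu),\qquad t_j(x+\lambda,\nu-q_j\lambda)=t_j(x,\nu)\tag{6}$$
for $w\in W$ and $\lambda\in\Lambda$. As $N\equiv n\pmod 2$, the summand of (5) is invariant under $W\ltimes\Lambda$.

Fix $x_0\in\overline{\mathfrak A}$. Let $\psi$ be a smooth $W\ltimes\Lambda$-invariant function supported within a small distance $\varepsilon'$ of the orbit of $x_0$. Let $Z_r[\psi]$ be (5) with $\psi(x)$ inserted. The function
$$f_0(z)=\psi(x_0+z)\Big(\frac{\varpi(z)}{D(x_0+z)}\Big)^N\qquad(|z|<\varepsilon'),$$
extended by zero, is smooth and $W_L$-invariant.

Give $P_L=Q^*\oplus\mathfrak z$ the product of counting measure and Lebesgue measure. For a type $\xi$, define
$$B_j(\mu)=\sum_{w\in W_L}\operatorname{sgn}(w)\,D\Big(y_j+\frac{w\mu}{rp_j}\Big)\,e(\langle w\mu,\xi_j\rangle),$$
$$I_\xi(r)=\frac1{|W_L|}\int_{\mu\in P_L,\ \varpi(\mu)\ne0}f_0(\mu/r)\,e\Big(\frac{E|\mu|^2}{2r}\Big)\frac{\prod_jB_j(\mu)}{\varpi(\mu)^N}\,d\mu .$$

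**Lemma 4.** *We have*
$$Z_r[\psi]=\Pi_r\,\theta\,r^{Nm_L}\sum_\xi\frac{e(r\Phi_\xi)}{\prod_j|W_j|}\,I_\xi(r).\tag{7}$$

*Proof.* The stabiliser of $x_0$ in $W\ltimes\Lambda$ acts on $z=x-x_0$ as $W_L$. We may therefore replace the sum over the alcove by $|W_L|^{-1}$ times the sum over $x=x_0+z$ with $|z|<\varepsilon'$. Here $\mu=rz$ runs through $P-rx_0$, subject to $\varpi(\mu)\ne0$.

Index the $j$-th inner sum by $(q_jx_0+\nu)/p_j$ modulo $\Lambda$, and split it into $W_L$-orbits. The point $w\xi_j$ corresponds to $\nu=w\nu_j+q_j(wx_0-x_0)$. By (6), its term is $\operatorname{sgn}(w)\,t_j(x_0+w^{-1}z,\nu_j)$. So the orbit of $\xi_j\in\Xi_j$ contributes
$$|W_j|^{-1}\,e\Big(r\Phi_j(x_0,\nu_j)+\frac{q_j|\mu|^2}{2p_jr}\Big)B_j(\mu).$$

Each coroot is an integer multiple of its root, so $x_0\in P_L$. The lattice $P\subset P_L$ has covolume $1/\theta$ and annihilator $\Lambda/Q$. Poisson summation gives, for $\phi\in C_c^\infty(P_L)$,
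$$\sum_{\mu\in P-rx_0}\phi(\mu)=\theta\sum_{\nu_0\in\Lambda/Q}\int_{P_L}\phi(\mu)\,e(\langle\mu+rx_0,\nu_0\rangle)\,d\mu .$$
This applies to our summand, because $\varpi$ is constant in the $\mathfrak z$-directions.

Finally, $\langle w\mu-\mu,\nu_0\rangle\in\mathbb Z$ for $\mu\in P_L$, and $D$ is $\Lambda$-periodic. So the extra exponential has exactly the effect of adding $\nu_0$ to $\xi_1$ in $B_1$ and in $\Phi_\xi$. ∎

## 6. Proof of Theorem B

We choose a small $\varepsilon>0$ depending only on $x_0$, subject to finitely many conditions stated below. We then take $\varepsilon'$ with $4|E|\varepsilon'<\varepsilon$.

For smooth $f$ supported in $|z|<\varepsilon'$, set
$$k_r[f](s)=r^l\int_{\mathfrak t}f(z)\,e\big(r(\tfrac12E|z|^2-\langle z,s\rangle)\big)\,dz .$$
Its restriction to $\mathfrak s$ is the Fourier transform of
$$\phi_f(\lambda)=\int_{\mathfrak z}f\Big(\frac{\lambda+\mu'}r\Big)\,e\Big(\frac{E|\lambda+\mu'|^2}{2r}\Big)d\mu'\qquad(\lambda\in\mathfrak s).$$
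Integration by parts gives, also for all derivatives,
$$k_r[f](s)=O\big((r|s|)^{-\infty}\big)\qquad(|s|\ge\varepsilon/2).\tag{8}$$
If $E\ne0$, completing the square and applying stationary phase gives
$$e\Big(\frac{r|s|^2}{2E}\Big)k_r[f](s)\sim\Big(\frac{ir}E\Big)^{l/2}\sum_{k\ge0}\frac1{k!}\Big(\frac i{4\pi rE}\Big)^k(\nabla^{2k}f)(s/E),\tag{9}$$
uniformly with all derivatives. Here $\nabla^2$ is the Laplacian of $\mathfrak t$.

### Step 1. Unbalanced types contribute $O(r^{-\infty})$ in total

Let $\xi_{\mathfrak z}$ be the $\mathfrak z$-component of $\sum\xi_j$. These vectors lie in finitely many translates of a lattice, with bounded multiplicity. Take $\varepsilon$ smaller than every nonzero $|\xi_{\mathfrak z}|$.

Expand the $B_j$ and put $\mu=\lambda+rz'$, with $\lambda\in Q^*$ and $z'\in\mathfrak z$. The integral over $z'$ has phase $r(\frac12E|z'|^2+\langle z',\xi_{\mathfrak z}\rangle)$, whose gradient has norm at least $r|\xi_{\mathfrak z}|/2$. The amplitudes and their derivatives are bounded uniformly in $\lambda$, $\xi$ and $r$. Only polynomially many $\lambda$ occur. Hence $I_\xi=O((r|\xi_{\mathfrak z}|)^{-\infty})$, and we may sum over $\xi$.

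### Step 2. For balanced $\xi$, $I_\xi$ has an expansion in powers of $r^{-1/2}$

Consider the multiple Bernoulli series
$$\mathcal B(s)=\sum_{\lambda\in Q^*,\ \varpi(\lambda)\ne0}\frac{e(\langle\lambda,s\rangle)}{\varpi(\lambda)^N}.$$
Since $N\ge1$ and the roots of $L$ span $\mathfrak s$, this distribution is a bounded periodic function. It is polynomial on each chamber of a locally finite arrangement of affine hyperplanes. This is proved in [BV, §5], following work of Szenes.

Expanding the $B_j$ writes $I_\xi$ as a finite sum of terms
$$\sum_{\varpi(\lambda)\neq0}\phi_f(\lambda)\frac{e(\langle\lambda,\eta\rangle)}{\varpi(\lambda)^N}=\int_{\mathfrak s}\mathcal B(\eta+s)\,k_r[f](s)\,ds .$$
Here $f$ is independent of $r$, and $\eta=\sum w_j\xi_j\in\mathfrak s$ with $w_j\in W_L$.

Take $\varepsilon$ so small that every wall within distance $\varepsilon$ of such an $\eta$ passes through it. On $|s|<\varepsilon$, the function $\mathcal B(\eta+s)$ is then a finite sum of locally bounded functions $b_d(s)$, positively homogeneous of integer degrees $d\ge0$. By (8), the region $|s|\ge\varepsilon$ is negligible.

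If $E=0$, then $k_r[f](s)=r^l\hat f(rs)$. So $\int b_d\,k_r[f]$ is a constant times $r^{l-\dim\mathfrak s-d}$.

If $E\ne0$, insert (9). When $\mathfrak s=0$ this already gives the expansion. Otherwise, polar coordinates reduce each term to
$$\int_0^\infty e\Big(-\frac{rt^2}{2E}\Big)\beta(t)\,dt,\qquad\beta\in C_c^\infty([0,\infty)).$$
By one-dimensional stationary phase, this has an expansion in powers of $r^{-1/2}$.

### Step 3. Balanced types that are not realised contribute $O(r^{-\infty})$

For strictly dominant $\lambda\in Q^*$, let $\chi_\lambda$ be the character of $K$ with highest weight $\lambda-\delta_L$. Its dimension is $d_\lambda=\varpi(\lambda)\operatorname{vol}(L/T)$. Let
$$\mathcal A(s)=\prod_{\alpha\in R_L^+}2i\sin\pi\langle\alpha,s\rangle$$
be the Weyl denominator of $K$.

Expand $D$ in each $B_j$ as a sum over $W$, and apply the Weyl character formula to the sum over $W_L$. The integrand of $I_\xi$ is $W_L$-invariant, so we obtain
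$$I_\xi=\operatorname{vol}(L/T)^N\sum_{\sigma\in W^n}J_\sigma\prod_j\beta_j(\sigma_j),\tag{10}$$
where
$$\beta_j(\sigma_j)=i^{-|R^+|}\operatorname{sgn}(\sigma_j)\,e(\langle\sigma_j\delta,y_j\rangle)\,\mathcal A\Big(\xi_j+\frac{\sigma_j\delta}{rp_j}\Big),$$
$$J_\sigma=\sum_\lambda\phi_f(\lambda)\,d_\lambda^{-N}\prod_j\chi_\lambda(c_j(r)),\qquad c_j(r)=\exp_K\Big(\xi_j+\frac{\sigma_j\delta}{rp_j}\Big).$$
In $J_\sigma$ the amplitude is $f(z)=f_0(z)\,e(\langle z_{\mathfrak z},\sum_j\sigma_j\delta/p_j\rangle)$. It is $W_L$-invariant, and $f(0)=f_0(0)$.

Define the class function $\Theta_r=\sum_\lambda\phi_f(\lambda)\,d_\lambda\chi_\lambda$. Schur orthogonality gives the Frobenius formula
$$J_\sigma=\int_{K^{2g+n}}\Theta_r\circ F_r,\qquad F_r=\prod_i[a_i,b_i]\prod_jk_j\,c_j(r)\,k_j^{-1},\tag{11}$$
with Haar probability measure in the variables $a_i,b_i,k_j$. The Weyl formula and Poisson summation give
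$$\mathcal A(s)\,\Theta_r(\exp_Ks)=\operatorname{vol}(K)\,r^{m_L}\sum_{\nu\in Q}k_r[f\varpi](\nu-s)\qquad(s\in\mathfrak s).\tag{12}$$

Locally, $\mathcal A$ is a nonvanishing function times a product of affine linear forms. By Hadamard's lemma, the supremum of a smooth function is thus controlled by finitely many derivatives of its product with $\mathcal A$. So (8) and (12) show that $\Theta_r=O(r^{-\infty})$ uniformly outside the $\varepsilon$-ball about $1\in K$.

If $\xi$ is not realised, the compact set $F(M_\xi)$ misses $1$. Take $\varepsilon$ so small that it misses the $2\varepsilon$-ball. For large $r$, the image of $F_r$ then misses the $\varepsilon$-ball. The $\beta_j$ are bounded, so (10) and (11) give $I_\xi=O(r^{-\infty})$.

### Conclusion

Each $x_0\in\overline{\mathfrak A}$ now has a radius $\varepsilon'$ for which every $Z_r[\psi]$ has an expansion of the required form. Its phases are $e(r\Phi_\xi)$ with $\xi$ realised, and by Lemma 1 these $\Phi_\xi$ lie in $\operatorname{CS}(\mathcal M)$. Cover the compact alcove by finitely many of these balls, and sum over a subordinate invariant partition of unity. ∎

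## 7. Proof of Theorem C

Let $E\ne0$. Only finitely many $x_0\in\overline{\mathfrak A}$ have realised types. Choose the cover so that each of them lies only in the ball centred at it. Then $\psi(x_0)=1$ for these balls, and all other balls contribute $O(r^{-\infty})$.

By §§3 and 6, $Z_r(X)$ is, up to $O(r^{-\infty})$, a sum of terms of (7), one for each component $\mathcal C$. Each term is $e(r\operatorname{CS}(\mathcal C))$ times an expansion in powers of $r^{-1/2}$. It remains to find its leading term.

Fix a component and its type. In choosing $\varepsilon$, we also require that (F2) holds on the preimage under $F$ of the $2\varepsilon$-ball. We further require that the analytic function $|\Psi|^2$ has no nonzero critical value there.

**The kernel.** Near $s=0$, only $\nu=0$ matters in (12). Apply (9) to $f\varpi$. The coefficients are $W_L$-anti-invariant on $\mathfrak s$, so their quotients by $\mathcal A$ are smooth and invariant. By the smooth Chevalley restriction theorem, these quotients extend to smooth invariant functions on $\mathfrak k$.

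We have $\mathcal A(s)=i^{m_L}\varpi(s)(1+O(|s|^2))$ and $\dim L=l+2m_L$. Hence, uniformly for $s\in\mathfrak k$ with $|s|<2\varepsilon$,
$$\Theta_r(\exp s)\sim\operatorname{vol}(K)\Big(\frac{ir}E\Big)^{\dim L/2}e\Big(-\frac{r|s|^2}{2E}\Big)\sum_{k\ge0}b_k(s)\,r^{-k}.\tag{13}$$
The $b_k$ are smooth and supported in $|s|<\varepsilon$, and
$$b_0(0)=f_0(0)=s_G(x_0)^n\,\Delta(\gamma_0)^{-N}.$$

**The integrals $J_\sigma$.** On the relevant region, $\log F_r=\Psi+\Psi_1/r+\cdots$ is smooth in $1/r$. So $r(|\log F_r|^2-|\Psi|^2)$ is smooth in $1/r$. Its limit $2\langle\Psi,\Psi_1\rangle$ vanishes on $\Psi^{-1}(0)$.

Insert (13) in (11), absorb this difference into the amplitude, and integrate over the fibres of $K^{2g+n}\to M_\xi$. We get an oscillatory integral on $M_\xi$ with phase factor $e^{-\pi i(r/E)|\Psi|^2}$. Its amplitude has an expansion in $1/r$ with smooth coefficients, and the first coefficient equals $f_0(0)$ on $\Psi^{-1}(0)$.

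Truncate the expansion at an order greater than $c/2$. Bound the remainder trivially, and apply Lemma 3 with $t=r/E$ to each coefficient. Using (2), we find for every $\sigma$ that
$$J_\sigma=f_0(0)\Big(\frac{ir}E\Big)^{(\dim L-c)/2}\frac{(\operatorname{vol}K)^{1-2g}\,|\mathbf m|}{\prod_j\Delta_j\operatorname{vol}(L/G_j)}\,(1+o(1)).\tag{14}$$

**The coefficients $\beta_j$.** As $z\to0$,
$$\mathcal A(\xi_j+z)=i^{m_L}s_L(\xi_j)\,\Delta_j\,\varpi_j(z)(1+O(|z|)),$$
$$D(y_j+z)=s_G(y_j)\,\Delta(\gamma_j)\,\varpi_j(z)(1+O(|z|)).$$
The first formula gives $\beta_j(\sigma_j)=O(r^{-m_j})$, and
$$\sum_{\sigma_j\in W}\beta_j(\sigma_j)=\frac{i^{m_L}s_L(\xi_j)\Delta_j}{(rp_j)^{m_j}}\Big(\big[\varpi_j(\partial/2\pi i)D\big](y_j)+O(1/r)\Big).$$
Differentiating the Weyl denominator formula of $G_j$ at $0$ gives
$$\varpi_j(\partial/2\pi i)\,\varpi_j=i^{-m_j}|W_j|\,\varpi_j(\delta_j).$$
With the expansion of $D$ at $y_j$, this yields
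$$\sum_{\sigma_j\in W}\beta_j(\sigma_j)=i^{m_L-m_j}s_L(\xi_j)s_G(y_j)\,\frac{|W_j|\,\Delta_j\,\Delta(\gamma_j)}{(rp_j)^{m_j}\operatorname{vol}(G_j/T)}\,(1+o(1)).\tag{15}$$
This sum has exact order $r^{-m_j}$, and each of its terms is $O(r^{-m_j})$. So the errors in (14) remain of lower order after summation in (10).

**Assembly.** Substitute (10), (14) and (15) into (7). The factors $|W_j|$ and $\Delta_j$ cancel. The power of $p_j$ is $-l/2-m_j=-\frac12\dim V_j$. These powers combine with the $\Delta(\gamma_j)$ and $|f_0(0)|$ to give the constant $C$ of Theorem A.

The group volumes combine to
$$(\operatorname{vol}T)^{2g-2}\,\theta\,\operatorname{vol}(L/T)^{N-n}\,(\operatorname{vol}K)^{1-2g}=\frac{\theta^{2g}}{\operatorname{vol}L}.$$
By (4), the leading coefficient therefore has modulus $\operatorname{Vol}(\mathcal C)$.

By Theorem A and an Euler characteristic count on $\Sigma$,
$$h^1=(2g-2)\dim L+2\sum_j(m_L-m_j)+2h^0 .$$
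So the power of $r$ is
$$l(g-1)+Nm_L-\sum_jm_j+\frac{\dim L-c}2=\Big(\frac{h^1}2-h^0\Big)+\Big(\frac{h^0}2-\frac{\dim\mathcal N}4\Big)=d_{\mathcal C}.$$
The remaining factor is the root of unity
$$\zeta_{\mathcal C}=\zeta\,s_G(x_0)^n\,e\Big(\operatorname{sgn}(E)\,\frac{2h^0-\dim\mathcal N}{16}\Big)\prod_ji^{m_L-m_j}s_L(\xi_j)\,s_G(y_j).\tag{16}$$
This proves Theorem C. ∎
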